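# Absolute stability with one nonlinearity is NP-hard, and the Zames–Falb test is never sharp below the Nyquist gain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a stable continuous-time linear system in feedback with one scalar time-invariant nonlinearity. We prove that deciding absolute stability is NP-hard, for both the sector class and the slope-restricted class. The stability margin of a plant of order $n$ is NP-hard to approximate even within a factor $2^{n^{1-\delta}}$. We also determine when the O'Shea–Zames–Falb test gives the exact margin: it does so if and only if it reaches the Nyquist gain. Thus every rational counterexample to the Kalman conjecture also refutes the conjectured necessity of the test. The ratio of the true margin to the multiplier margin is unbounded already in order four.

## 1. Introduction

Consider

$$\dot x=Ax-B\varphi(Cx),\qquad G(s)=C(sI-A)^{-1}B,\tag{1}$$

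where $x\in\mathbb R^n$, $A$ is Hurwitz, $(A,B,C)$ is minimal, and $\varphi:\mathbb R\to\mathbb R$ is continuous with $\varphi(0)=0$. We use three classes of nonlinearities:

- $\mathrm S_k$: all difference quotients lie in $[0,k]$;
- $\mathrm{Lip}_k$: all difference quotients lie in $[-k,k]$;
- $\mathrm{Sec}_k$: $|\varphi(y)|\le k|y|$ for all $y$.

The plant is *absolutely stable* on a class if, for every $\varphi$ in the class, all solutions tend to $0$. It is *exponentially stable* on the class if $|x(t)|\le c_1e^{-c_2t}|x(0)|$ with common constants $c_1,c_2>0$. The absolute stability problem, which goes back to Lur'e and Postnikov in 1944, asks for a usable necessary and sufficient condition.

An O'Shea–Zames–Falb (OZF) multiplier is a function $M(\omega)=m_0-\hat h(\omega)$, where $h$ is a positive measure on $\mathbb R$ with $\|h\|\le m_0$. If

$$\inf_\omega\operatorname{Re}\,[M(\omega)(1/k+G(i\omega))]>0,\tag{2}$$

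then the plant is absolutely stable on $\mathrm S_k$ [2,3]. For odd nonlinearities, $h$ may be a signed measure.

Let $k_{ZF}$, $k_{AS}$ and $k_N$ be the suprema of those $k$ for which, respectively, (2) is feasible, the plant is absolutely stable on $\mathrm S_k$, and $A-cBC$ is Hurwitz for all $c\in[0,k]$. Then

$$0<k_{ZF}\le k_{AS}\le k_N .$$

Kalman conjectured that $k_{AS}=k_N$. This is true up to order three and false in order four [5]. The Carrasco conjecture [4], restated as open in [1], asserts that $k_{ZF}=k_{AS}$.

### Previous results

Heath, Carrasco and Zhang [1] give phase conditions that rule out multipliers. They leave open whether such plants fail to be absolutely stable. The test is known to be necessary for larger uncertainty classes: see Khong and Su [6] and, for vector nonlinearities in discrete time, Kharitenko and Scherer [7]. Seiler and Carrasco [8] construct destabilizing nonlinearities from certain discrete-time phase limitations.

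In July 2026, Kharitenko [9] disproved the discrete-time conjecture. For one plant with $k_{ZF}\approx1.84$, he gave an exact computer-generated stability certificate at $k=2$ and numerical certificates up to $k\approx2.147$. I know of no earlier counterexample for rational continuous-time plants.

Known hardness results in robust stability use many uncertain parameters or switching modes [10–12]. I know of none for the single-loop problem (1).

### New results

**Theorem 1.** Fix $\delta\in(0,1)$ and put $K_n=2^{n^{1-\delta}}$. There is a polynomial-time map from instances of Exact Cover by 3-Sets to rational triples $(A,B,C)$, of order $n$, with the following properties.

1. $A-cBC$ is Hurwitz for all $|c|\le K_n$.
2. If an exact cover exists, then for some $\rho\in(0,1)$, system (1) with $\varphi(y)=\frac12(y+\rho\sin y)$ has a solution that does not tend to $0$.
3. If no exact cover exists, the plant is exponentially stable on $\mathrm{Sec}_{K_n}$.

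Exact Cover by 3-Sets is NP-complete [13]. Hence absolute stability is coNP-hard on $\mathrm S_1$, on its odd subclass, and on the classical sector $0\le\varphi(y)/y\le1$. It is also NP-hard to distinguish $k_{AS}\le1$ from $k_{AS}\ge K_n$.

Unless P = NP, no polynomial-time criterion is exact, or even approximately exact within such a factor. Unless NP = coNP, no system of polynomial-size, efficiently checkable certificates covers all absolutely stable plants.

**Theorem 2.** For every plant (1), if $k_{ZF}<k_N$ then $k_{ZF}<k_{AS}$. Equivalently,

$$k_{ZF}=k_{AS}\iff k_{ZF}=k_N .$$

The same holds for odd nonlinearities with signed multipliers.

For example, O'Shea's plant $s^2/(s^2+s/2+1)^2$ has $k_N=\infty$, and $k_{ZF}\le32.61$ by [1]. It is therefore a counterexample to the Carrasco conjecture.

**Theorem 3.** For every $K$ there is a fourth-order plant that is exponentially stable on $\mathrm{Lip}_K$, although (2) is infeasible at $k=1$, even with signed multipliers.

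The reduction in Theorem 1 uses numbers with polynomially many bits, so strong NP-hardness is not claimed. Theorem 2 does not cover plants with delay.

Sections 2–4 prove Theorems 1 and 3. Section 5 proves Theorem 2 and is independent of them.

## 2. Banks of weakly damped oscillators

In Sections 2–4, the constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute.

Let $\omega_1,\dots,\omega_N$ be integers of either sign, with distinct nonzero absolute values. Put $\Omega=\max|\omega_j|$ and $R=\Omega/\min|\omega_j|$. On $\mathbb C^N$ consider

$$\dot z_j=(i\omega_j-\varepsilon)z_j+i\varepsilon\varphi(y),\qquad y+ip=\sum_jz_j,\tag{3}$$

with $y,p$ real. This is a system (1) of order $2N$. Denote its realization by $(A_0,B_0,C)$. Its transfer function is

$$G_\varepsilon(s)=\sum_j\frac{\varepsilon\omega_j}{(s+\varepsilon)^2+\omega_j^2},$$

and its energy balance is

$$\tfrac{d}{dt}|z|^2=2\varepsilon\big(\varphi(y)p-|z|^2\big).\tag{4}$$

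Instability will come from resonances between modes of opposite signs. This mechanism is familiar from Cherry's Hamiltonian example and from explosive wave interactions.

For $\kappa_0>0$, define the *shifted plant*

$$(A,B,C)=(A_0+\kappa_0B_0C,\ 2\kappa_0B_0,\ C).\tag{5}$$

Closing (5) with a nonlinearity $\psi$ gives (3) with $\varphi(y)=2\kappa_0\psi(y)-\kappa_0y$.

Write $\langle\cdot\rangle$ for the mean over $t\in[0,2\pi]$. For $z\in\mathbb C^N$ set

$$y_z(t)+ip_z(t)=\sum_jz_je^{i\omega_jt},\qquad P_\varphi(z)=\langle\varphi(y_z)p_z\rangle .$$

The class $\mathrm{Sec}_K$ has no common modulus of continuity. The next lemma substitutes for one.

**Lemma 1.** Let $\varphi\in\mathrm{Sec}_K$, $|z|=1$ and $0<\eta\le1$. Suppose $y\in C^1[0,2\pi]$ satisfies $|y-y_z|\le\eta$ and $|\dot y-\dot y_z|\le\eta\Omega$. Then

$$|\langle(\varphi(y)-\varphi(y_z))p_z\rangle|\lesssim KN^2R\,\eta^{1/(12N)}.$$

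*Proof.* Nazarov's inequality [14] states that a trigonometric polynomial $h$ with at most $k$ terms satisfies $\sup|h|\le(14/|E|)^{k-1}\sup_E|h|$ for every set $E$ of normalized measure $|E|>0$.

Take $h=\dot y_z/\Omega$. It has at most $2N$ terms, and $\sup|h|\ge1/(\sqrt2R)$. With $d=\eta^{1/3}$, the set $E=\{|h|\le\sqrt d\}$ therefore has measure $\lesssim R\eta^{1/(12N)}$.

Write $p_z=wh+e$, where

$$w=\frac{p_zh}{h^2+d^2},\qquad e=\frac{p_zd^2}{h^2+d^2}.$$

Then $|w|\le\sqrt N/d$, $|\dot w|\le2N\Omega/d^2$ and $\langle|e|\rangle\le\sqrt N(|E|+d)$. If $\Phi'=\varphi$, the integrand equals

$$\frac w\Omega\frac{d}{dt}\big(\Phi(y)-\Phi(y_z)\big)+\varphi(y)\,w\,\frac{\dot y_z-\dot y}{\Omega}+\big(\varphi(y)-\varphi(y_z)\big)e .$$

On the relevant range $|\varphi|\le2K\sqrt N$, so $|\Phi(y)-\Phi(y_z)|\le2K\sqrt N\eta$. Integrate the first term by parts. The three means are then $O(KN^{3/2}d)$, $O(KNd^2)$ and $O(KN(|E|+d))$. ∎

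**Lemma 2.** Let $K\ge1$, and let $\mathcal F\subset\mathrm{Sec}_K$ be closed under the scalings $\varphi\mapsto\varphi(\lambda\,\cdot)/\lambda$, $\lambda>0$. Suppose $P_\varphi(z)\le\frac12$ for all $\varphi\in\mathcal F$ and $|z|=1$. Then (3) is exponentially stable on $\mathcal F$ whenever $0<\varepsilon\le(2KNR)^{-c_0N}$, where $c_0$ is an absolute constant.

*Proof.* By scaling, assume $|z(0)|=1$. Gronwall's inequality shows that on $[0,2\pi]$, $z(t)$ is within $O(\varepsilon KN)$ of $(z_j(0)e^{i\omega_jt})_j$. Also $\dot y=\sum_j\operatorname{Re}((i\omega_j-\varepsilon)z_j)$. Hence Lemma 1 applies with $\eta=O(\varepsilon KN^{3/2})$.

For large $c_0$ we obtain $\langle\varphi(y)p\rangle\le\frac58$ and $\langle|z|^2\rangle\ge\frac78$. By (4), $|z(2\pi)|^2\le1-\pi\varepsilon$. Rescale and iterate. ∎

### Resonance expansion

Let $W$ be an integer $N\times d$ matrix, and let $\Lambda=\{\nu\in\mathbb Z^N:W^{\mathsf T}\nu=0\}$. Write $\mathbb E$ for the mean over $\theta\in\mathbb T^d$. Put

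$$z_j=a_je^{i\alpha_j},\qquad Y+i\Pi=\sum_jz_je^{i(W\theta)_j}.$$

The Jacobi–Anger expansion gives

$$\mathbb E\,e^{i\xi Y}=\sum_{\nu\in\Lambda}T_\nu(\xi),\qquad T_\nu(\xi)=\prod_ji^{\nu_j}J_{\nu_j}(\xi a_j)e^{i\nu_j\alpha_j}.\tag{6}$$

Since $\sum_j\partial Y/\partial\alpha_j=-\Pi$, differentiation gives

$$\mathbb E[e^{i\xi Y}\Pi]=-\frac1\xi\sum_{\nu\in\Lambda}\Big(\sum_j\nu_j\Big)T_\nu(\xi).\tag{7}$$

This is the Fourier transform of the signed measure $\sigma_z$ defined by $\int\varphi\,d\sigma_z=\mathbb E[\varphi(Y)\Pi]$. If $|z|=1$, then $\sigma_z$ is supported in $[-\sqrt N,\sqrt N]$.

We use the following facts about Bessel functions [15,16]. For real $x$, $\sum_{k\in\mathbb Z}J_k(x)^2=1$. For integers $k\ne0$,

$$|J_k(x)|\le|x|,\qquad |J_k(x)|\le0.675\,|k|^{-1/3}.$$

In particular $|J_k|\le0.54$ for $|k|\ge2$. Finally,

$$b:=\max|J_1|=J_1(a_*)=0.5818\ldots,\qquad a_*=1.8411\ldots,$$

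with $J_1''(a_*)<0$ and $J_0(a_*)=b/a_*<0.32$.

## 3. Proof of Theorem 1

### 3.1 Construction

An instance consists of three-element sets $S_1,\dots,S_m\subset\{1,\dots,3q\}$. The question is whether $q$ of them partition the ground set. We may assume $m\ge q$.

Let $r$ be the least multiple of $4$ satisfying

$$r\ge\max(m^2,r_0),\qquad r/2\ge(2(m+1)r)^{1-\delta},$$

where $r_0$ is a large absolute constant. Then $r$ is polynomial in $m$. We use $N=(m+1)r$ modes, indexed by $(j,l)$ with $0\le j\le m$ and $1\le l\le r$. Thus $n=2N$ and $K_n\le2^{r/2}$.

Let the first columns of $W$ be the coefficient vectors of the equations

$$\nu_{jl}=\nu_{j,l+1}\quad(l<r),\qquad\sum_{j:\,e\in S_j}\nu_{j1}=\nu_{01}\quad(1\le e\le3q).$$

Append a last column $w^*$, with $w^*_{jl}=2^{jr+l}$ for $l<r$ and $w^*_{jr}=-\sum_{l<r}2^{jr+l}$. This column imposes no further condition on $\Lambda$. Hence $\Lambda$ consists of the vectors $\nu_{jl}=\nu_j$ satisfying

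$$\sum_{j:\,e\in S_j}\nu_j=\nu_0\qquad(1\le e\le3q).\tag{8}$$

Let $d$ be the number of columns of $W$. With $c_3$ a large absolute integer, set

$$L=2^{c_3N^2},\qquad\varepsilon=1/L,\qquad\lambda=(1,L,\dots,L^{d-1})^{\mathsf T},\qquad\omega=W\lambda.$$

The entries of $w^*$ have distinct nonzero absolute values, and those of $\omega/L^{d-1}$ differ from them by at most $2/L$. So $\omega$ is admissible in (3), and $R\le2^N$.

Put $s=(q+1)r$. Choose an integer $\kappa_0\in[2b^{-s},4b^{-s}]$, which requires only $O(\log s)$ digits of $b$. The reduction outputs the shifted plant (5). It runs in polynomial time.

Set $K=3\cdot2^{r/2}\kappa_0=2^{O(N)}$. Under (5), nonlinearities in $\mathrm{Sec}_{K_n}$ correspond to nonlinearities $\varphi\in\mathrm{Sec}_K$ in (3). Linear functions have $P_\varphi=0$, so Lemma 2 proves assertion 1.

We will replace time averages by torus averages. Expanding $t/2\pi$ in base $L$ shows that the closed curve $t\lambda$ is $(2\pi/L)$-dense in $\mathbb T^d$ in the maximum metric. For continuous $g$, the function $\bar g(\theta)=\langle g(\theta+t\lambda)\rangle$ has mean $\mathbb Eg$ and is constant on this curve. Therefore

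$$|\langle g(t\lambda)\rangle-\mathbb Eg|\le\sup_{|\theta-\theta'|_\infty\le2\pi/L}|\bar g(\theta)-\bar g(\theta')|.\tag{9}$$

Finally, define

$$\pi_l(\nu)=\prod_{j=0}^m|J_{\nu_j}(\xi a_{jl})|,$$

so that $|T_\nu|=\prod_l\pi_l(\nu)$. Since $\sum_{\nu\in\Lambda}\pi_l(\nu)^2\le1$, Cauchy–Schwarz gives

$$\sum_{\nu\in\Lambda}\pi_l(\nu)\pi_{l'}(\nu)\le1.\tag{10}$$

### 3.2 No exact cover implies stability

Let $|z|=1$. Summing (8) over $e$ shows that the sum of all $N$ coordinates of $\nu\in\Lambda$ is $s\nu_0$. So only terms with $\nu_0\ne0$ contribute to (7).

For such a term, the sets $S_j$ with $\nu_j\ne0$ cover the ground set. A cover by $q$ triples would be exact, so there are at least $q+1$ of them. Consequently

$$\pi_l(\nu)\le b^{q+2},\qquad\pi_l(\nu)\le|\nu_0|^{-1/3},\qquad\pi_l(\nu)\le\min(1,|\xi|).$$

In (7), use (10) for two values of $l$, the second bound for three values, the third bound for one, and the first bound for the rest. This yields

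$$|\mathbb E[e^{i\xi Y}\Pi]|\le s\,b^{(q+2)(r-6)}\min(1,|\xi|^{-1}).$$

By Plancherel's theorem, $\sigma_z$ has a density of $L^2$ norm at most $s\,b^{(q+2)(r-6)}$. Thus, for $\varphi\in\mathrm{Sec}_K$,

$$|\mathbb E[\varphi(Y)\Pi]|\le KN^2b^{(q+2)(r-6)}\le12N^2(\sqrt2\,b)^r\,b^{-6(q+2)}\le\tfrac14.$$

The last step holds for large $r_0$, because $\sqrt2\,b<0.83$, $q\le\sqrt r$ and $N\le2r^{3/2}$.

Apply (9) to $g=\varphi(Y)\Pi$. Here $\bar g(\theta)=P_\varphi(e^{iW\theta}z)$, with the rotation taken coordinatewise. Lemma 1 bounds the error by $2^{O(N)}L^{-1/(12N)}$, which is at most $\frac14$ for large $c_3$. Hence $P_\varphi(z)\le\frac12$, and Lemma 2 proves assertion 3.

### 3.3 An exact cover implies instability

Fix an exact cover. Call a mode $(j,l)$ *active* if $j=0$ or $S_j$ is one of the $q$ chosen sets. There are $s$ active modes, and their indicator vector $\nu^*$ lies in $\Lambda$. Put

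$$h=s^{-2},\qquad\gamma=a_*^2-2h,\qquad\kappa=\gamma/(2b^s)<\kappa_0.$$

Take $\varphi(y)=\kappa\sin y$ in (3). Under (5), this corresponds to the nonlinearity in assertion 2 with $\rho=\kappa/\kappa_0$.

Let $\vartheta=\pi/2+\sum_{\rm active}\alpha_{jl}$ modulo $2\pi$. Define a nonempty compact set $\mathcal B$, not containing $0$, by

$$|a_{jl}^2-\gamma|\le h\ \text{ (active)},\qquad a_{jl}^2\le\tfrac14\ \text{ (inactive)},\qquad|\vartheta|\le h.\tag{11}$$

We show that the time-$2\pi$ map of (3) sends $\mathcal B$ into itself.

**The averaged field.** Let $\mathcal E(z)=-\kappa\,\mathbb E\cos Y$, and put

$$f_{jl}(z)=-z_{jl}+i\,\mathbb E\big[\varphi(Y)e^{-i(W\theta)_{jl}}\big]=-z_{jl}+2i\,\frac{\partial\mathcal E}{\partial\bar z_{jl}}.$$

In the rotating coordinates $e^{-i\omega_{jl}t}z_{jl}$, the right side of (3) is $\varepsilon$ times a field with Lipschitz constant at most $1+\kappa N$. Gronwall's inequality and (9) therefore give, for $z(0)=z\in\mathcal B$,

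$$z(2\pi)=z+2\pi\varepsilon\big(f(z)+\mathrm{err}\big),\qquad|\mathrm{err}|\le2^{O(N)}/L.\tag{12}$$

**The dominant resonance.** Let $g=\prod_{\rm active}J_1(a_{jl})$. Since $4\mid s$, separating the terms $\pm\nu^*$ in (6) at $\xi=1$ gives

$$\mathcal E=-2\kappa g\sin\vartheta+\mathcal E_1 .$$

On $\mathcal B$, every other $\nu\in\Lambda$ satisfies $\pi_l(\nu)\le0.93\,b^{q+1}$. To see this, note that each active factor is at most $b$. If some inactive coordinate of $\nu$ is nonzero, its factor is at most $\frac12$. Otherwise (8) forces $\nu=\nu_0\nu^*$ with $|\nu_0|\ne1$, and each active factor is at most $0.54$.

Each factor of $T_\nu(1)$ is a Fourier coefficient of $t\mapsto\exp(i\operatorname{Re}(z_{jl}e^{it}))$. Its derivatives in unit directions of $z_{jl}$ are therefore bounded by $1$. Differentiation affects one value of $l$, and we use (10) for two others. Hence

$$|\nabla_{z_{jl}}\mathcal E_1|\le\kappa(0.93\,b^{q+1})^{r-3}\le2(0.93)^{r-3}b^{-3(q+1)}\le h^3$$

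for large $r_0$.

**Invariance.** In polar coordinates, the field $f$ reads

$$(a^2)'=-2a^2-2\partial_\alpha\mathcal E,\qquad\alpha'=a^{-1}\partial_a\mathcal E.$$

On $\mathcal B$, active amplitudes satisfy $a_*-a_{jl}\asymp h$. So $J_1'(a_{jl})\asymp h$ is positive, and $2\kappa g=\gamma(1+O(sh^2))$. Along $f$ we obtain

$$\begin{aligned}
(a_{jl}^2-\gamma)'&=-2(a_{jl}^2-\gamma)+O(sh^2)&&\text{(active)},\\
(a_{jl}^2)'&=-2a_{jl}^2+O(h^3)&&\text{(inactive)},\\
\vartheta'&=-2\kappa g\sin\vartheta\sum_{\rm active}\frac{J_1'(a_{jl})}{a_{jl}J_1(a_{jl})}+O(sh^3).
\end{aligned}$$

The main term in the last line is $-c(z)\vartheta$, with $c(z)\asymp sh$ positive. Thus, for large $r_0$, each constraint $|F|\le\beta$ in (11) satisfies

$$dF(f)=-cF+e,\qquad h\le c\le2,\quad|e|\le c\beta/2.$$

The functions $F$ have first and second derivatives of size $O(N)$ near $\mathcal B$. For large $c_3$, (12) and Taylor's formula give

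$$F(z(2\pi))=(1-2\pi\varepsilon c)F(z)+2\pi\varepsilon(e+e'),\qquad|e'|\le h^2/2\le c\beta/2.$$

Hence $|F(z(2\pi))|\le\beta$. So $\mathcal B$ is invariant, and solutions starting in it do not tend to $0$. This proves assertion 2 and Theorem 1. ∎

## 4. Proof of Theorem 3

Take $N=2$ and $W=\omega=(m,-(m+1))^{\mathsf T}$, with $m$ large. Then $\Lambda=\mathbb Z\,(m+1,m)$ and $P_\varphi(z)=\int\varphi\,d\sigma_z$.

Let $|z|=1$. The measure $\sigma_z$ has total mass zero, so its primitive $U$ is supported in $[-\sqrt2,\sqrt2]$. By (7),

$$|\hat U(\xi)|\lesssim\sum_{l\ge1}(lm)^{2/3}\,\frac{|J_{lm}(a_2\xi)|}{\xi^2}.$$

The Weber–Schafheitlin formula [16] gives, for $k\ge2$,

$$\int_0^\infty\frac{J_k(x)^2}{x^4}\,dx=\frac{2}{3\pi(k^2-\frac14)(k^2-\frac94)}.$$

Since $a_2\le1$, it follows that $\|U\|_2\lesssim\sum_l(lm)^{-4/3}\lesssim m^{-4/3}$. Therefore

$$|P_\varphi(z)|=\Big|\int\varphi'U\Big|\lesssim m^{-4/3}\operatorname{Lip}(\varphi).$$

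By Lemma 2, for all small $\varepsilon$, (3) is exponentially stable on $\mathrm{Lip}_{cm^{4/3}}$, where $c>0$ is absolute.

Let $G$ be the shifted plant (5) with $\kappa_0=8m$. It is exponentially stable on $\mathrm{Lip}_K$ once $8m(2K+1)\le cm^{4/3}$. Moreover,

$$H:=1+G=\frac{1+8mG_\varepsilon}{1-8mG_\varepsilon}.$$

As $\varepsilon\to0$, we have $G_\varepsilon(im)\to-i/2$ and $G_\varepsilon(i(m+1))\to i/2$. The corresponding arguments of $H$ tend to $\mp2\arctan(4m)$, and $2\arctan(4m)>\pi-1/(2m)$. Since $(2m+1)/(2m)<\pi/2$, for small $\varepsilon$ we have

$$|(m+1)\arg H(im)-m\arg H(i(m+1))|>(2m+1-\tfrac12)\pi.$$

By [1, Theorem 3b], this inequality excludes every suitable multiplier for $H$, signed or not. ∎

## 5. Proof of Theorem 2

Notation is reset in this section. Implied constants may depend on the plant and on the solution considered.

We treat both versions together. Let $\mathcal S_k$ be $\mathrm S_k$ or its odd subclass. Correspondingly, let $\Gamma=\{1\}\times\mathbb R$ or $\Gamma=\{\pm1\}\times\mathbb R$. For $g=(\epsilon,\tau)\in\Gamma$ put

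$$(gx)(t)=\epsilon x(t+\tau),\qquad\chi_g(\omega)=\epsilon e^{i\omega\tau}.$$

Let $\Gamma'=\{g\in\Gamma:\tau\ne0\}$. The admissible multipliers have the form

$$M=c+\int_{\Gamma'}(1-\chi_g)\,d\nu(g),$$

with $c\ge0$ and $\nu$ a finite positive measure.

Suppose, for a contradiction, that $k_{ZF}=k_{AS}<k_N$. Rescale $G$ so that $k_{ZF}=k_{AS}=1$, and put $H(\omega)=1+G(i\omega)$. There are multipliers $M_j$ and numbers $\eta_j\downarrow0$ with

$$\operatorname{Re}[M_j(H+\eta_j)]>0\quad\text{on }\mathbb R.\tag{13}$$

We will extract a limiting solution and a limiting multiplier, and show that complementary slackness between them is impossible.

### 5.1 Limiting objects

A *trajectory* means a bounded nonzero solution of (1) on all of $\mathbb R$, for some $\varphi\in\mathcal S_1$. Write

$$y=Cx,\qquad u=\varphi(y),\qquad v=y-u.$$

Both $u$ and $v$ are nondecreasing functions of $y$. Since $A$ is Hurwitz, $v$ is obtained from $u$ by the convolution operator with symbol $-H$.

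The class $\mathcal S_k$ is compact under locally uniform convergence. Solutions are preserved by $\Gamma$ and by the rescalings $(\varphi,x)\mapsto(\varphi(\lambda\,\cdot)/\lambda,\ x/\lambda)$, $\lambda>0$. Also $|\dot x|\lesssim|x|$. Since $k_N>1$, we have three further facts.

- **(F1)** $H(\omega)\notin(-\infty,0]$ for every real $\omega$.
- **(F2)** No trajectory satisfies $u=cy$ on a negative half-line with a constant $c\in[0,1]$. Indeed, a Hurwitz linear system has no nonzero solution bounded in backward time.
- **(F3)** On no interval are $u$ and $v$ both constant. Otherwise observability gives $\dot x=0$ there, so $x$ is an equilibrium, contrary to (F2).

**Lemma 3.** Absolute stability on $\mathcal S_k$ implies exponential stability on $\mathcal S_{k'}$ for some $k'>k$. Consequently, a trajectory exists.

*Proof.* By compactness there is a $T$ such that every solution with $\varphi\in\mathcal S_k$ and $|x(0)|=1$ reaches $|x|<\frac12$ within time $T$. If $k'$ is close to $k$, comparison of $\varphi\in\mathcal S_{k'}$ with $(k/k')\varphi$ gives the same statement with $\frac34$. Rescaling and iterating gives exponential stability. In particular, the plant is not absolutely stable on $\mathcal S_1$.

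Suppose $|x(t)|/|x(0)|$ is uniformly bounded over $t\ge0$ and $\varphi\in\bigcup_{k<1}\mathcal S_k$. The bound then persists on $\mathcal S_1$. Suitable translates of a solution not tending to $0$ converge to a trajectory.

Otherwise, take convergent solutions whose maxima $|x_j(t_j)|$ satisfy $|x_j(t_j)|/|x_j(0)|\to\infty$. Then $t_j\to\infty$, and a subsequence of $x_j(t_j+\cdot)/|x_j(t_j)|$ converges to a trajectory. ∎

The first assertion also shows that $k_{AS}$ is unchanged if one uses the $L^2$ notion of stability in [1]. Exponential stability of a globally Lipschitz system gives finite $L^2$ gain, while $L^2$ stability gives convergence by controllability.

Next we compactify the multipliers, as in the proof of the Lévy–Khintchine formula. For $\epsilon=1$, put $w(g)=\tau^2/(1+\tau^2)$ and $\ell(g)=\tau/(1+\tau^2)$. For $\epsilon=-1$, put $w(g)=1$ and $\ell(g)=0$. A *generalized multiplier* is a function

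$$M(\omega)=c+i\beta\omega+\sigma\omega^2+\int_{\Gamma'}\big(1-\chi_g(\omega)+i\omega\ell(g)\big)\,d\nu(g),\tag{14}$$

where $c,\sigma\ge0$, $\beta\in\mathbb R$, $\nu\ge0$, $\int w\,d\nu<\infty$, and $(c,\beta,\sigma,\nu)\ne0$. The integrand is $O((1+\omega^2)w(g))$, so $M$ is continuous.

**Lemma 4.** Any sequence of nonzero multipliers has a subsequence which, after positive rescaling, is locally uniformly bounded and converges in distributions to a generalized multiplier. If all the measures are carried by $|\tau|\le T$, then so is the limiting $\nu$, and the convergence is pointwise.

*Proof.* Write the multipliers in the form (14), with $\sigma_j=0$. Normalize so that $c_j+|\beta_j|+\int w\,d\nu_j=1$. Pass to limits of $c_j$, of $\beta_j$, and of the measures $w\nu_j$ on the one-point compactification of $\Gamma$.

The kernel $(1-\chi_g+i\omega\ell)/w$ extends continuously with value $\omega^2/2$ at $(1,0)$ and value $2$ at $(-1,0)$. As $g\to\infty$ it tends to $1$ in distributions, by the Riemann–Lebesgue lemma. Limiting mass at these three points therefore contributes to $\sigma$ or $c$. The normalization shows that the limiting data are not all zero. Under the support assumption no mass reaches infinity, so we may pass to the limit at each fixed $\omega$. ∎

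### 5.2 Complementary slackness

Let $\Psi(y)=\int_0^y\varphi-\frac12\varphi(y)^2$, and define

$$D(y_1,y_0)=\int_{y_0}^{y_1}(\varphi(s)-\varphi(y_0))(1-\varphi'(s))\,ds\ge0.$$

With $u_i=\varphi(y_i)$ and $v_i=y_i-u_i$, we have

$$D(y_1,y_0)=\Psi(y_1)-\Psi(y_0)+u_0(v_0-v_1).\tag{15}$$

Thus $D$ is jointly continuous in $(\varphi,y_1,y_0)$. If $D(y_1,y_0)=0$, the integral formula shows that there is a $y_*$ between $y_0$ and $y_1$ such that

$$\varphi\text{ is constant between }y_0\text{ and }y_*,\qquad\mathrm{id}-\varphi\text{ is constant between }y_*\text{ and }y_1.\tag{16}$$

We attach a spectral measure to each trajectory. Put $I_j=\mathbb R$ if $x\in L^2$, and $I_j=[-j,j]$ otherwise. Put

$$E_j=\int_{I_j}|x|^2,\qquad d\mu_j=\frac{|\widehat{u1_{I_j}}|^2}{2\pi E_j}\,d\omega .$$

Since $|u|+|\dot u|\lesssim|x|$, these measures have bounded mass. For $|\tau|\le1$,

$$\int(1-\cos\omega\tau)\,d\mu_j\lesssim\tau^2+|\tau|/E_j,$$

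where the last term is absent in the $L^2$ case. Hence the $\mu_j$ are tight. A subsequence converges weakly to a measure $\mu$, and $\int\omega^2d\mu<\infty$ by Fatou's lemma. Along this subsequence, write $[q]=\lim E_j^{-1}\int_{I_j}q$.

For a finite real measure $k$ with finite first moment,

$$\|k*(u1_{I_j})-(k*u)1_{I_j}\|_2\le\|u\|_\infty\int\sqrt{2|t|}\,d|k|(t).$$

The left side vanishes in the $L^2$ case, and $E_j\to\infty$ otherwise. So for any two such measures,

$$[(k_1*u)(k_2*u)]=\int\operatorname{Re}\big(\hat k_1\overline{\hat k_2}\big)\,d\mu.\tag{17}$$

**Lemma 5.** Let $M$ be a generalized multiplier with $\operatorname{Re}(MH)\ge0$ on $\operatorname{supp}\mu$. Then $\operatorname{Re}(MH)=0$ on $\operatorname{supp}\mu$, and $[D(gy,y)]=0$ for every $g\in\operatorname{supp}\nu\subset\Gamma'$.

*Proof.* The function $\Psi$ is even in the odd case. Hence (15) and (17) give

$$f(g):=[D(gy,y)]=-\int\operatorname{Re}((1-\chi_g)H)\,d\mu\ge0.$$

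The $C^2$ function $\tau\mapsto f(1,\tau)$ has a minimum at $0$. Therefore

$$\int\operatorname{Re}(i\omega H)\,d\mu=0,\qquad\int\omega^2\operatorname{Re}H\,d\mu\le0.$$

Also $\int\operatorname{Re}H\,d\mu=-[uv]\le0$. By Fubini's theorem,

$$0\le\int\operatorname{Re}(MH)\,d\mu=c\int\operatorname{Re}H\,d\mu+\sigma\int\omega^2\operatorname{Re}H\,d\mu-\int f\,d\nu.$$

Each term on the right is nonpositive, so all terms vanish. Continuity of $MH$ and $f$ finishes the proof. ∎

To turn averaged identities into exact ones, we rescale at peaks. Fix $T>0$. Call $p\in\mathbb Z$ an *$L$-peak* if

$$|x(nT)|\le e^{|n-p|/L}|x(pT)|\qquad\text{for all }n\in\mathbb Z.$$

For given $n$, a maximizer of $p\mapsto e^{-|n-p|/L}|x(pT)|$ exists, and it is an $L$-peak by the triangle inequality. Thus every $n$ has an $L$-peak $p$ with

$$|x(nT)|\le e^{-|n-p|/L}|x(pT)|.\tag{18}$$

If $p_L$ is an $L$-peak and $L\to\infty$, a subsequence of $x(p_LT+\cdot)/|x(p_LT)|$ converges to a trajectory.

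**Lemma 6.** Let $q$ be either $D(gy,y)$ for a fixed $g$, or $(k*u)^2$ for a fixed real compactly supported measure $k$. If some trajectory has $[q]=0$, then some trajectory has $q\equiv0$.

*Proof.* This is immediate if $x\in L^2$. Otherwise take $T=1$ and fix an integer $L$. Let $\mathcal P_j$ be the set of $L$-peaks with $|p|\le j-L$. Summing the squares of (18), and using boundedness of $x$ for the remaining peaks, gives

$$E_j\le c_L\Big(1+\sum_{p\in\mathcal P_j}|x(p)|^2\Big).$$

On the other hand, $\sum_{p\in\mathcal P_j}\int_{p-L}^{p+L}q=o(E_j)$. Hence some $L$-peak satisfies $\int_{p-L}^{p+L}q\le|x(p)|^2/L$. Rescale there and let $L\to\infty$. The quantity $q$ scales quadratically and passes to the limit. ∎

### 5.3 Rigidity

**Lemma 7.** Under the hypothesis of Lemma 5, $\nu\ne0$.

*Proof.* Suppose $M=c+i\beta\omega+\sigma\omega^2$. The rational function $\operatorname{Re}(MH)$ is not identically zero. Otherwise $\omega=0$ would give $c=0$, and $\omega\to\infty$ would give $\sigma=0$. Then $H$ would be real on $\mathbb R$, which forces the stable, strictly proper $G$ to vanish.

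So the real zero set $Z$ of $\operatorname{Re}(MH)$ is finite and symmetric. It contains $\operatorname{supp}\mu$ by Lemma 5. Choose a real compactly supported $k$ whose Fourier transform has real zero set exactly $Z$. For example, apply $\prod_{\omega\in Z}(d/dt-i\omega)$ to a high convolution power of $e^{-t}1_{[0,1]}$.

By (17) and Lemma 6, some trajectory satisfies $k*u=0$. Being bounded, $u$ then has the form $\sum_{\omega\in Z}u_\omega e^{i\omega t}$, and so does $v$. Write $\langle\cdot\rangle$ for the long-time mean. Since $u\dot v=\frac d{dt}\Psi(y)$ has mean zero,

$$0=-\sum_{\omega\in Z}\operatorname{Re}(MH)|u_\omega|^2=c\langle uv\rangle+\sigma\langle\dot u\dot v\rangle.$$

Both $uv$ and $\dot u\dot v$ are nonnegative trigonometric polynomials. If $c>0$ or $\sigma>0$, one of them vanishes identically. By analyticity, $u$ or $v$ is constant. Since $H$ has no real zeros, both are constant, contrary to (F3).

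If $c=\sigma=0$, then $H$ is real on $Z$, and hence positive there by (F1). As $u\not\equiv0$, this gives $\langle uv\rangle=-\sum H|u_\omega|^2<0$, a contradiction. ∎

**Lemma 8.** Suppose a trajectory satisfies $D(gy,y)\equiv0$, where $g=(\epsilon,\tau)\in\Gamma'$. Write $u_n=g^nu$, and similarly $v_n$ and $y_n$.

(a) If $u_{n+1}(t)\ne u_n(t)$, then $v_m(t)=v_{n+1}(t)$ for all $m\ge n+1$.

(b) Either $x$ decays exponentially as $t\to\pm\infty$, or some trajectory $\bar x$ satisfies $g\bar x=\bar x$.

*Proof.* (a) A monotone function takes only countably many values on its intervals of constancy. Hence (16) and continuity give two implications:

- if $u_{m+1}\ne u_m$ throughout an interval, then $v_{m+1}$ is constant there;
- if $v_{m+1}\ne v_m$ throughout an interval, then $u_m$ is constant there.

By the first, $v_{n+1}$ is constant on an open interval $J\ni t$. If $v_m$ is constant on $J$, the second implication and (F3) force $v_{m+1}=v_m$ on $J$. Induction proves (a).

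(b) Fix $t$. By (a), in each direction $n\to\pm\infty$, one of the sequences $u_n(t)$, $v_n(t)$ is eventually constant.

Suppose $x$ does not decay exponentially at both ends. By (18) with $T=|\tau|$, there are infinitely many $L$-peaks for every $L$. Rescale at peaks escaping to infinity in one direction. We obtain a new trajectory, again called $x$, such that for every $t$ one of the two sequences is constant on all of $\mathbb Z$.

Thus $\varphi$ is affine, with slope $0$ or $1$, on the closed convex hull $J_t$ of $\{y_n(t):n\in\mathbb Z\}$. Consequently the averages $\frac1m\sum_{n=0}^{m-1}g^nx$ solve (1). A subsequence converges to a bounded solution $\bar x$ with $g\bar x=\bar x$.

It remains to exclude $\bar x=0$. In that case $0\in J_t$ for all $t$, so $u=a(t)y$ with $a(t)\in\{0,1\}$ measurable and $|\tau|$-periodic. Hence $x$ is a solution, bounded on $\mathbb R$, of a periodic linear system. By Floquet theory, $n\mapsto y_n(t)$ is a finite sum $\sum c_\zeta\zeta^n$ with $|\zeta|=1$.

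This real sequence has mean zero, so it either vanishes or takes both signs. Whenever $y(t)\ne0$, the interval $J_t$ is therefore a neighbourhood of $0$, and $a(t)=\varphi'(0)$. So $u$ is a constant multiple of $y$, contrary to (F2). ∎

**Lemma 9.** No trajectory is fixed by an element of $\Gamma'$.

*Proof.* Suppose otherwise, and let $T_0$ be the infimum of $|\tau|$ over all $(\epsilon,\tau)\in\Gamma'$ that fix some trajectory. Such a trajectory is nonconstant and $2|\tau|$-periodic. Its derivative has mean zero and satisfies $|\ddot x|\lesssim|\dot x|$ almost everywhere, with a constant depending only on the plant. Hence $\|\dot x\|_\infty\lesssim|\tau|\,\|\dot x\|_\infty$, and $T_0>0$.

Choose a trajectory fixed by $g_0=(\epsilon_0,\tau_0)$ with $0<|\tau_0|<2T_0$. By (17), its spectral measure is supported on $\Sigma=\{\omega:\chi_{g_0}(\omega)=1\}$.

On $\Sigma$, the value of $\chi_g$ depends only on $g$ modulo $g_0$. We may therefore move the measures of the multipliers in (13) into $|\tau|\le|\tau_0|/2$ without changing their values on $\Sigma$. Mass landing at $\tau=0$ is discarded or absorbed into $c$. The resulting multipliers are nonzero by (13).

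Lemma 4 now gives a generalized multiplier with $\operatorname{Re}(MH)\ge0$ on $\Sigma$ and with $\nu$ carried by $0<|\tau|\le|\tau_0|/2<T_0$. By Lemma 7, there is a $g\in\operatorname{supp}\nu$. Lemma 5 and periodicity give $D(gy,y)\equiv0$. A periodic trajectory does not decay, so Lemma 8(b) produces a trajectory fixed by $g$. This contradicts the definition of $T_0$. ∎

### 5.4 End of the proof

Apply Lemma 4 to (13). We obtain a generalized multiplier with $\operatorname{Re}(MH)\ge0$ on $\mathbb R$. By Lemmas 3 and 7, $\nu\ne0$. By Lemmas 5 and 6, some trajectory has $D(gy,y)\equiv0$ for one $g\in\operatorname{supp}\nu$. By Lemmas 8 and 9, this trajectory decays exponentially at both ends.

Its $\hat u$ is then real-analytic and nonzero, so its spectral measure has full support. Applying Lemma 5 to this trajectory gives

$$\operatorname{Re}(MH)\equiv0,\qquad D(gy,y)\equiv0\quad\text{for all }g\in\operatorname{supp}\nu.\tag{19}$$

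Let $g=(\epsilon,\tau)\in\operatorname{supp}\nu$, and suppose $u(t)\ne0$. Since $u_n(t)\to0$ as $n\to-\infty$, we have $u_{n+1}(t)\ne u_n(t)$ for some $n<0$. By Lemma 8(a), $v_m(t)$ is constant for $m\ge0$. It tends to zero, so

$$u(t)\ne0\ \Longrightarrow\ v(t)=v(t+\tau)=0.\tag{20}$$

**The odd case.** By (20), $uv\equiv0$. So the continuous function $\varphi(s)/s$ takes only the values $0$ and $1$ on $(0,\max|y|]$. It is therefore constant there. As $\varphi$ is odd, this contradicts (F2).

**The general case.** Now $\epsilon=1$, and we regard $\nu$ as a measure on $\mathbb R\setminus\{0\}$. The open sets $P=\{u\ne0\}$ and $Q=\{v\ne0\}$ are disjoint. They are nonempty by (F2), and their union is dense by (F3). Hence (20) gives

$$\overline P+\tau\subset\overline P,\qquad\overline Q-\tau\subset\overline Q$$

for all $\tau\in\operatorname{supp}\nu$. The same inclusions hold for all $\tau$ in the additive semigroup $\mathcal T$ generated by $\operatorname{supp}\nu\cup\{0\}$.

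Suppose first that $\operatorname{supp}\nu$ generates a dense subgroup of $\mathbb R$. Choose intervals $J\subset P$ and $J'\subset Q$. There are $t_1<t_2$ in $\mathcal T$ whose difference is smaller than the lengths of both. The points

$$nt_1+m(t_2-t_1),\qquad0\le m\le n,$$

lie in $\mathcal T$ and have gaps at most $t_2-t_1$ along some half-line. So either $J+\mathcal T\subset\overline P$ or $J'-\mathcal T\subset\overline Q$ contains a negative half-line. On it, $v=0$ or $u=0$ respectively, contrary to (F2).

Otherwise $\operatorname{supp}\nu$ lies in a discrete subgroup. Then $\nu$ is finite, and

$$M=c+i\beta'\omega+\sigma\omega^2+m(\omega),\qquad m(\omega)=\int(1-e^{i\omega\tau})\,d\nu,$$

with $m$ periodic. As $\omega\to\infty$, we have $G(i\omega)\to0$ and $i\omega G(i\omega)\to CB$. So (19) forces $\sigma=0$, and then forces $\operatorname{Re}m(\omega)$ to have a limit. Being periodic, $\operatorname{Re}m$ is constant, and so equals $\operatorname{Re}m(0)=0$. Thus $\int(1-\cos\omega\tau)\,d\nu=0$ for all $\omega$, which gives $\nu=0$.

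This final contradiction proves Theorem 2. ∎
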